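# On the components of Kottwitz–Viehmann varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $F$ be a complete discretely valued field with ring of integers $\mathcal O$, uniformizer $t$ and algebraically closed residue field $k$. The characteristics of $F$ and $k$ are arbitrary. Let $G$ be a split connected reductive group over $\mathcal O$ with split maximal torus $T$, root system $R$ and Weyl group $W$. For a dominant $\lambda\in X_*(T)$ and a regular semisimple $\gamma\in G(F)$ we set
$$X^\lambda_\gamma=\{g\in G(F)/G(\mathcal O);\ g^{-1}\gamma g\in G(\mathcal O)t^\lambda G(\mathcal O)\}.$$
Kottwitz and Viehmann [KV] determined when this variety is nonempty. For $\lambda=0$ it is the group version of an affine Springer fibre [KL], [Be]. Let $T_\gamma$ be the connected centralizer of $\gamma$; the group $T_\gamma(F)$ acts on $X^\lambda_\gamma$.

Suppose for a moment that $F=k((t))$ and that the characteristic of $k$ does not divide $|W|$. Then the dimension of $X^\lambda_\gamma$ is known by work of Bouthier and Chi [Bo], [C1], and $X^\lambda_\gamma$ is equidimensional [C1]. Chi conjectured that the number of $T_\gamma(F)$-orbits on its irreducible components is a certain weight multiplicity of the Langlands dual group, and he proved this for unramified $\gamma$. The best result known to us is due to He [H3], who proved the conjecture when the Newton point of $\gamma$ is integral. In mixed characteristic, Chi [C2] found the dimension of affine Springer fibres when the residue characteristic is not bad.

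In this paper we prove Chi's conjecture for every $\gamma$. We also show that the dimension formula and the count of components of maximal dimension hold for every $F$. This includes mixed characteristic, bad residue characteristic and wildly ramified $\gamma$.

**0.2.** The subsets of affine flag varieties that occur below meet each Schubert variety in a constructible set. In mixed characteristic "variety" means perfect variety, see [Z], [BS]. The dimension of such a subset $Y$ is the supremum of the dimensions of these intersections. A *top component* of $Y$ is the closure in $Y$ of an irreducible subvariety of dimension $\dim Y$.

Let $\mathrm{val}$ be the valuation of $\bar F$ with $\mathrm{val}(t)=1$ and let $\bar{\mathcal O}$ be its ring. Let $\kappa:G(F)\to\pi_1(G)$ be the Kottwitz homomorphism. Let $\rho$ be half the sum of the positive roots. We write $Z_G$, $G_{der}$, $G_{ad}$ for the centre, derived group and adjoint group. Let $m_\lambda(\mu)$ be the multiplicity of the weight $\mu$ in the irreducible representation of highest weight $\lambda$ of the dual group.

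**0.3.** Define $\nu_\gamma\in X_*(T_\gamma)_{\mathbb Q}$ by $\langle\xi,\nu_\gamma\rangle=\mathrm{val}\,\xi(\gamma)$ for all characters $\xi$ of $T_\gamma$. Its dominant conjugate $\bar\nu_\gamma\in X_*(T)_{\mathbb Q}$ is the Newton point of $\gamma$. We set
$$\Delta(\gamma)=\sum_\alpha \mathrm{val}(1-\alpha(\gamma)),$$
the sum being over the roots of $T_\gamma$. Let $a(\gamma)$ be the Artin conductor of the Galois module $X_*(T_\gamma)_{\mathbb Q}$.

There is a unique $\mu_\gamma\in X_*(T)$ such that $\kappa(t^{\mu_\gamma})=\kappa(\gamma)$ and $\bar\nu_\gamma-\mu_\gamma$ is a combination of simple coroots with coefficients in $[0,1)$. (In [C1] the dominant conjugate of $\mu_\gamma$ is used; this gives the same multiplicities.)

**Theorem 0.4.** *The variety $X^\lambda_\gamma$ is nonempty if and only if $\kappa(\gamma)=\kappa(t^\lambda)$ and $\bar\nu_\gamma\le\lambda$. In that case:*

(i) $\dim X^\lambda_\gamma=\langle\rho,\lambda\rangle+(\Delta(\gamma)-a(\gamma))/2$;

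(ii) *the number of $T_\gamma(F)$-orbits on the set of top components of $X^\lambda_\gamma$ is $m_\lambda(\mu_\gamma)$.*

Under the hypotheses of [C1] every irreducible component is a top component, so (ii) is Chi's conjecture. We do not prove equidimensionality for other $F$.

**0.5.** One step of the proof uses the bound behind Lusztig's notion of a small conjugacy class [L1], [L2]. On the Bruhat cell of an elliptic element of minimal length, a Borel subgroup acts by conjugation with finite stabilizers modulo the centre. This bounds from below the dimension of the intersection of the cell with any class that meets it, and the class is small when the bound is attained. In [L1] this is applied to classes which are not unipotent, and the components of the intersections are counted.

We apply it to the cosets $\bar P\dot\tau$, where $\bar P$ is the reductive quotient of a parahoric subgroup and $\tau$ has length zero. When $\bar P$ is as large as possible, such a coset contains a Coxeter element of $G$ itself (2.3). The classes which meet the cell of this element are small (2.4), and the cross-section of 1.4 gives a homogeneity statement in $G(F)$ (2.5). The case $\tau\ne1$ is what is needed for non-integral Newton points.

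The passage from there to Theorem 0.4 follows the comparison with affine Deligne–Lusztig varieties introduced by He [H2], [H3]. It uses the theorems of Zhou–Zhu, Nie and He–Zhou–Zhu recalled in 3.4. Elements with finite Coxeter part and cross-sections in loop groups were used in the Frobenius-twisted setting in [HNY], [N2].

In §1 we work over $k$. In §2 we treat the case where $\nu_\gamma$ is central. The theorem is proved in §3.

**0.6.** If $\kappa(\gamma)\ne\kappa(t^\lambda)$ then $X^\lambda_\gamma=\emptyset$. Assume that $\kappa(\gamma)=\kappa(t^\lambda)$. Let $\Gamma$ be the absolute Galois group of $F$. The homomorphism $T_\gamma(F)\to X_*(T_\gamma)_\Gamma$ of [Ko, §7] is surjective. Its kernel $T_\gamma(F)^0$ is a connected proalgebraic group, so it fixes each top component.

It follows that $T_\gamma(F)$ permutes transitively the connected components of the affine Grassmannian. It also follows that the orbits in (ii) correspond to the orbits of the coinvariants of the coroot lattice of $T_\gamma$ on the top components lying in the neutral component. These data depend only on the images of $\gamma$ and $\lambda$ in $G_{ad}$, and so do the right hand sides in (i), (ii).

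Now $G_{ad}$ is the quotient by a split central torus of a group with simply connected derived group, and $\gamma,\lambda$ lift to that group with equal $\kappa$. Hence we assume from now on that

(a) *$G_{der}$ is simply connected and $Z_G$ is a split torus.*

Property (a) is inherited by Levi subgroups. It implies that $\pi_1(G)$ is torsion free and that $T_\gamma$ is the full centralizer of $\gamma$.

## 1. Groups over the residue field

**1.1.** Let $E$ be a connected component of a reductive group over $k$ with identity component $H$. Let $\mathcal B$ be the variety of Borel subgroups of $H$. Let $W_H$ be the Weyl group, with length function $l$. Fix $B\in\mathcal B$ with unipotent radical $U$. The component $E$ induces an automorphism $\delta$ of $W_H$ and of $B/U$. Let $r_E=\dim(B/U)^\delta$.

For $g\in E$, $u\in W_H$ we set
$$\mathcal Y_u(g)=\{B'\in\mathcal B;\ \mathrm{pos}(B',gB'g^{-1})=u\},\qquad \mathcal B_g=\mathcal Y_1(g),\qquad e(g)=\dim\mathcal B_g .$$
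We say that $g$ is *regular* if $e(g)=0$. We say that $u$ has *full support* if it lies in no proper $\delta$-stable standard parabolic subgroup.

Let $E_B$ be the set of elements of $E$ which normalize $B$. A *slab* is the inverse image in $E_B$ of a $B/U$-conjugacy class in $E_B/U$. Slabs are smooth, irreducible, of dimension $\dim B-r_E$, and they are parametrized by an affine variety.

We use the following facts, see [S2, 7.2] and [Sp, I.4, II.10.15]. Each $\mathcal B_g$ is nonempty. Each slab meets only finitely many $H$-conjugacy classes. For $g\in E$ we have

(a) $\dim Z_H(g)=r_E+2e(g)$.

Let $\mathbf c$ be the class of $g$. Each point of $\mathcal B_g$ determines a slab, constant on connected components. Counting pairs $(g',B')$ with $g'\in\mathbf c$, $B'\in\mathcal B_{g'}$ in two ways and using (a), we get

(b) *$\dim(\mathbf c\cap\Xi)\le\dim\Xi-e(g)$ for every slab $\Xi$, with equality for at least one $\Xi$.*

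In particular the class which is dense in a given slab is regular.

**Proposition 1.2.** *Let $g\in E$, $u\in W_H$.*

(a) $\dim\mathcal Y_u(g)\le l(u)+e(g)$.

(b) *If $g$ is regular then $\mathcal Y_u(g)$ is nonempty of pure dimension $l(u)$.*

(c) *Assume that $u$ has full support. If $g$ is not regular, the inequality in (a) is strict. If $g$ is regular, $Z_H(g)$ permutes transitively the irreducible components of $\mathcal Y_u(g)$.*

Parts (a), (b) are essentially known, see [H2], [HLa]; we prove them together with (c). For a slab $\Xi$ let
$$\mathcal Z=\{(g',B');\ g'\in\Xi,\ B'\in\mathcal Y_u(g')\}.$$
Let $\mathcal Z_v$ be the part where $\mathrm{pos}(B,B')=v$. The map $(g',B')\mapsto(B',g'B'g'^{-1})$ is a fibration of $\mathcal Z_v$, with irreducible fibres of dimension $\dim\Xi-l(v)$, over
$$\{(B',B'');\ \mathrm{pos}(B,B')=v,\ \mathrm{pos}(B',B'')=u,\ \mathrm{pos}(B,B'')=\delta(v)\}.$$
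The first two conditions define an irreducible variety of dimension $l(v)+l(u)$. On a dense open subset of it, $\mathrm{pos}(B,B'')$ is the Demazure product $v*u$. Hence $\dim\mathcal Z_v\le\dim\Xi+l(u)$. Equality holds only if $v*u=\delta(v)$, and then $\mathcal Z_v$ is irreducible.

Comparing lengths, the last condition forces $v*u=v=\delta(v)$. If $u$ has full support, every simple reflection is then a descent of $v$, so $v$ is the longest element. Thus

(d) *$\dim\mathcal Z\le\dim\Xi+l(u)$; if $u$ has full support, $\mathcal Z$ has at most one component of this dimension.*

Choosing $\Xi$ so that equality holds in 1.1(b), we obtain (a).

Let $g$ be regular. The set $\bigcup_{u'\le u}\mathcal Y_{u'}(g)$ is nonempty. It is the intersection, in the smooth variety $\mathcal B\times\mathcal B$, of the graph of $g$ with an irreducible subvariety of dimension $\dim\mathcal B+l(u)$. So all its components have dimension $\ge l(u)$. By (a), the pieces with $u'<u$ have smaller dimension. This proves (b).

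Let $u$ have full support. By (b) and (d), the part of $\mathcal Z$ over the dense class $\mathbf c$ of $\Xi$ is irreducible of dimension $\dim\Xi+l(u)$, and the rest of $\mathcal Z$ has smaller dimension. With 1.1(b) this gives the first assertion of (c). It also shows that $\{(g',B');g'\in\mathbf c,B'\in\mathcal Y_u(g')\}$ is irreducible. This gives the second assertion, since every regular class is dense in some slab.

**1.3.** Assume that the simple reflections of $W_H$ form one $\delta$-orbit. Then any two distinct points of $\mathcal B_g$ are opposite. If there are two such points, $\mathcal B_g$ is the union of one of them and of the group of $g$-fixed points on its unipotent radical. This group is connected [S2, 8.2]. It has dimension $\le1$, as one checks in type $A_1$ and in twisted type $A_2$. Hence

(a) *$\mathcal B_g$ is finite or is an irreducible curve.*

For a slab $\Xi$, the variety of pairs $(g,B')$ with $g\in\Xi$ and $B'\in\mathcal B_g$ opposite to $B$ is isomorphic to $U\times(\Xi/U)$. Hence

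(b) *this variety is irreducible of dimension $\dim\Xi$.*

**1.4.** We return to $G$. Let $r$ be its semisimple rank. Let $B=TU$ be a Borel subgroup and let $c$ be a product of the $r$ simple reflections in some order. Each orbit of $c$ on $R$ contains exactly one root $\beta>0$ with $c^{-1}\beta<0$. If $R$ is irreducible with Coxeter number $h$, each orbit has $h$ elements [Bou, VI.1.11]. Let $U_c$ be the product of the root subgroups of these $r$ roots $\beta$.

Let $\dot c$ be a representative of $c$ over an $\mathcal O$-algebra. We set $\Sigma=U_c\dot c$ and $C=B\dot cB\cap G_{der}\dot c$. Let $\chi:G\to\mathbb A^r$ be given by the characters of representations which restrict to the fundamental representations of $G_{der}$. Then:

(a) *conjugation defines an isomorphism of schemes $(B/Z_G)\times\Sigma\to C$;*

(b) *$\chi:\Sigma\to\mathbb A^r$ is an isomorphism of schemes.*

Here (b) is Steinberg's theorem [S1, 7.9]. Statement (a) follows from the isomorphism $U\times\Sigma\to U\dot cU$ of [S1, 8.9], [HL], and from the fact that $1-c$ maps the coweight lattice bijectively onto the coroot lattice.

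Gothic letters denote Lie algebras, here taken over $k$. We show:

(c) *if $g\in(B\dot cB)(k)$ then $(1-\mathrm{Ad}\,g)\mathfrak g+\mathfrak b=\mathfrak g$; if $g\in\Sigma(k)$ then $(1-\mathrm{Ad}\,g)\mathfrak g+\mathfrak u_c=\mathfrak g_{der}$.*

We adapt the argument of [L2, 5.2]. The first sum contains $\mathrm{Ad}(g^n)\mathfrak b$ for all $n$. If $B'$ lies on a minimal gallery from $B_1$ to $B_2$, then $\mathfrak b'\subset\mathfrak b_1+\mathfrak b_2$. Join the consecutive subgroups $g^nBg^{-n}$ by minimal galleries. The Lie algebras of all members of the resulting gallery lie in our sum, and this remains true after any braid move. In the braid monoid a power of $c$ is divisible by the longest element. So the sum contains the Lie algebras of two opposite Borel subgroups, and it equals $\mathfrak g$.

The second equality follows from the first. Indeed $\mathfrak b\cap\mathfrak g_{der}$ is tangent to $C$ at $g$, so by (a) it lies in $(1-\mathrm{Ad}\,g)\mathfrak b+\mathfrak u_c$.

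## 2. Central Newton points

**2.1.** Let $I$ be the Iwahori subgroup attached to an alcove in the apartment of $T$. Let $\tilde W=W_a\rtimes\Omega$ be the extended affine Weyl group, with set of simple reflections $S$. For $K\subset S$ generating a finite group $W_K$, let $P_K\supset I$ be the corresponding parahoric subgroup. For a parahoric subgroup $P$ let $P^+$ be its prounipotent radical and let $\bar P=P/P^+$.

In this section we assume that $\nu=\nu_\gamma$ is central. Let $\tau\in\Omega$ be the element with $\kappa(\dot\tau)=\kappa(\gamma)$. Let $r_\tau$ be the dimension of the fixed space of the linear part of $\tau$ on the span of the coroots. We set
$$d_\gamma=(\Delta(\gamma)+r-r_\tau-a(\gamma))/2.$$

Let $P=P_K$ with $K$ stable under $\tau$. Then §1 applies to $H=\bar P$ and $E=P\dot\tau/P^+$. The image in $E$ of $g\in P\dot\tau$ is denoted by $\bar g$ and is called its *reduction*. We set
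$$Y_P=\{g\in G(F)/P;\ g^{-1}\gamma g\in P\dot\tau\}.$$
Let $Y_P^{reg}$ be the subset where the reduction of $g^{-1}\gamma g$ is regular. We say that $P$ is *very special* if $\dim\bar P$ is maximal among the parahoric subgroups $P_K$ with $K$ stable under $\tau$.

**Theorem 2.2.** (a) *Let $P$ be very special. Then $Y_P^{reg}$ is a single $T_\gamma(F)$-orbit, of dimension $d_\gamma$. The stabilizer of a point maps onto the centralizer in $\bar P$ of the corresponding reduction.*

(b) $\dim Y_I=d_\gamma$.

The proof occupies the rest of this section. Points of the apartment are considered modulo the centre. For such a point $z$ we set $R_z=\{\alpha\in R;\alpha(z)\in\mathbb Z\}$.

**2.3.** We show:

(a) *if $P_K$ is very special then $W_K\tau$ contains an element $w$ whose linear part $c$ is a Coxeter element of $W$; moreover $c$ has exactly $r_\tau$ orbits on the roots of $\bar P_K$.*

We may assume that $R$ is irreducible. Then $\tau$ has $r_\tau+1$ orbits on $S$.

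Take any $w\in W_a\tau$ whose linear part $c$ is a Coxeter element. It has a unique fixed point $z$. After conjugating by $W_a$ we may assume that $z$ lies in the closed base alcove, in the facet of type $K_0$ say. Then $\tau z=z$ and $w\in W_{K_0}\tau$. Since $z$ is the only $\tau$-fixed point of this facet, $\tau$ has $r_\tau$ orbits on $K_0$.

The automorphism $c$ of $R_z$ fixes no nonzero vector. Hence, for any positive system of $R_z$, it makes at least $r_\tau$ positive roots negative. Use the positive system induced by a Borel subgroup as in 1.4. We see that $c$ has at least $r_\tau$ orbits on $R_z$. Thus $\bar P_{K_0}$ has at least $hr_\tau$ roots.

Now let $K$ be any proper $\tau$-stable subset of $S$. Let $K_j$ be the $\tau$-orbits of its connected components, and let $r_j$ be the number of $\tau$-orbits on $K_j$. Then $\sum r_j\le r_\tau$. Let $c_K$ be a product of simple reflections, one from each $\tau$-orbit in $K$.

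By Springer's theory of twisted Coxeter elements [Spr, §7], the root system of $K_j$ has $h_jr_j$ roots, where $h_j$ is the order of an eigenvalue of $c_K\tau$ on its span. (If $K_j$ has several connected components, apply this to the return map on one of them and extract a root of the eigenvalue.) The linear part of $c_K\tau$ lies in $W$. Hence $h_j\le h$, and equality forces this linear part to be a Coxeter element [Spr, 3.4, 4.2].

So $\bar P_K$ has at most $hr_\tau$ roots. If $P_K$ is very special, equality holds. If $r_\tau>0$ then some $h_j$ equals $h$ and we take $w=c_K\tau$. If $r_\tau=0$ then $K=K_0=\emptyset$ and we take the element $w$ found above. This proves (a).

**2.4.** Until the end of 2.6 we fix a very special $P$ and $w,c$ as in 2.3(a). We also fix a Borel subgroup $B\supset T$ such that $c$ is as in 1.4. Let $z\in X_*(T)_{\mathbb Q}$ represent the fixed point of $w$. Then $P$ is generated by $T(\mathcal O)$ and the root elements $x_\alpha(s)$ with $\mathrm{val}(s)+\alpha(z)\ge0$. We choose $\dot w\in\gamma\,G_{der}(F)$, which is possible since $T(\mathcal O)$ maps onto $(G/G_{der})(\mathcal O)$.

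Choose roots of $t$ in $\bar F$, so that $t^z$ and $t^\nu$ are defined. We set
$$\iota(p)=t^zpt^{-z}\quad(p\in P),\qquad \iota(g)=t^{-\nu}t^zgt^{-z}\quad(g\in P\dot w).$$
These elements lie in $G(\bar{\mathcal O})$, and $\dot c=\iota(\dot w)$ represents $c$. Reduction modulo the maximal ideal identifies $\bar P$ and $E$ with subsets of $G(k)$.

Let $P_j$ $(j>0)$ be the Moy–Prasad subgroups at $z$. The space $\mathfrak g=\mathfrak g(k)$ is graded by $\mathbb Q/\mathbb Z$, with $\mathfrak g_\alpha$ in degree $\alpha(z)$. The map $\iota$ identifies $P_j/P_{j+}$ with the piece of degree $j$, compatibly with the action of $E$.

We write $B_P=B(F)\cap P$. Its image $\bar B$ is a Borel subgroup of $\bar P$. By 2.3(a) and 1.4, the set $\bar B\dot w\bar B$ consists of the $\bar g\in E$ with $\mathrm{pos}(\bar B,\bar g\bar B\bar g^{-1})=u_0$, for an element $u_0$ of length $r_\tau$. We show:

(a) *a class in $E$ is regular if and only if it meets $\bar B\dot w\bar B$.*

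A regular class meets this set by 1.2(b). Conversely let $\bar g\in\bar B\dot w\bar B$. By 1.4(a), the stabilizer of $\bar B\in\mathcal Y_{u_0}(\bar g)$ in $Z_{\bar P}(\bar g)$ is $Z_G(k)$. By 1.1(a) and 1.2(a),
$$r_\tau+2e(\bar g)=\dim Z_{\bar P}(\bar g)-\dim Z_G\le\dim\mathcal Y_{u_0}(\bar g)\le r_\tau+e(\bar g).$$
Hence $e(\bar g)=0$. Equality holds throughout, so the class is small in the sense of [L1].

**2.5.** We show:

(a) *if $g_0\in B_P\dot wB_P$, then every $g\in P^+g_0$ is $P^+$-conjugate to an element of $(B(F)\cap P^+)g_0$.*

Suppose that $g=pbg_0$ with $p\in P_j$ and $b\in B(F)\cap P^+$. Conjugation by $y\in P_j$ adds $(1-\mathrm{Ad}\,\bar g_0)y$ to the class of $p$ in $P_j/P_{j+}$. The first equality in 1.4(c) holds in each degree. So we can choose $y$ such that the new class lies in $\mathfrak b$, and then absorb it into $b$. We have replaced $P_j$ by $P_{j+}$. The process converges, and (a) follows.

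Next we show:

(b) *let $g,g'\in P\dot w$ be $G(F)$-conjugate to $\gamma$, with regular reductions. Then $g,g'$ are $P$-conjugate. If $\bar g=\bar g'$ they are $P^+$-conjugate.*

By 2.4(a) we can conjugate so that $\bar g,\bar g'\in\bar B\dot w\bar B$; if $\bar g=\bar g'$ we use the same conjugation for both. By (a) we may then assume that $g,g'\in B_P\dot wB_P$.

Apply 1.4(a),(b) over $F$, with $\dot w$ as the representative of $c$. Since $\chi(g)=\chi(g')$, we have $g=b\sigma b^{-1}$ and $g'=b'\sigma b'^{-1}$ for unique $b,b'\in(B/Z_G)(F)$ and one element $\sigma\in U_c(F)\dot w$.

Now apply 1.4(a) over $\bar{\mathcal O}$ to $\iota(g)$ and $\iota(g')$. By uniqueness, $t^zbt^{-z}$ and $t^zb't^{-z}$ are integral. Looking at the root coordinates and using 0.6(a), we see that $b,b'$ lift to $B_P$. If $\bar g=\bar g'$, then 1.4(a) over $k$ shows that $b,b'$ have the same reduction, so $b'b^{-1}$ lifts to $P^+$. This proves (b).

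Finally we show:

(c) *$\gamma$ is $G(F)$-conjugate to an element of $(U_c(F)\cap P)\dot w$.*

Let $\sigma\in U_c(F)\dot w$ be the element with $\chi(\sigma)=\chi(\gamma)$. It is conjugate to $\gamma$ over $\bar F$. It is therefore conjugate to $\gamma$ over $F$, since $H^1(F,T_\gamma)=0$. The eigenvalues of $t^{-\nu}\gamma$ in any representation are units. So $\chi(\iota(\sigma))$ is integral, and $\iota(\sigma)$ is integral by 1.4(b). This proves (c).

By (c) and 2.4(a), $Y_P^{reg}$ is nonempty. By (b) it is a single $T_\gamma(F)$-orbit. The second sentence of (b), applied to $g$ and its conjugate by a lift of an element of $Z_{\bar P}(\bar g)$, gives the assertion on stabilizers in 2.2(a).

**2.6.** We compute $\dim Y_P^{reg}$. We may assume that $\gamma\in(U_c(F)\cap P)\dot w$. Let $\mathcal P,\mathcal P_{der}$ be the parahoric group schemes of $G,G_{der}$ at $z$, with Lie algebras $\Lambda,\Lambda_{der}$. Let $\Lambda_c=\Lambda\cap\mathfrak u_c(F)$. Let $\mathcal S$ be the affine space over $\mathcal O$ with $\mathcal S(\mathcal O)=(U_c(F)\cap P)\dot w$. For $\sigma\in\mathcal S(\mathcal O)$ we have

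(a) $(1-\mathrm{Ad}\,\sigma)\Lambda+\Lambda_c=\Lambda_{der}$.

Indeed, on the graded pieces of the Moy–Prasad filtration this is the second equality in 1.4(c).

Hence the conjugation map $\mathcal P\times\mathcal S\to\mathcal P_{der}\dot w$ is smooth. Its fibre over $\gamma$ is smooth over $\mathcal O$, with generic fibre $T_\gamma\times\{\gamma\}$. So the closure $\mathcal J$ of $T_\gamma$ in $\mathcal P$ is smooth, and $\mathrm{Lie}\,\mathcal J=\Lambda\cap\mathfrak t_\gamma$.

We have $Y_P^{reg}=T_\gamma(F)/\mathcal J(\mathcal O)$. A bounded subset of $T_\gamma(F)$ has finite image in $X_*(T_\gamma)_\Gamma$. So a Schubert variety meets only finitely many $T_\gamma(F)^0$-orbits in $Y_P^{reg}$. Let $\mathcal T$ be the Néron model of $T_\gamma$. By [LLR, 2.1], each of these orbits has dimension
$$\mathrm{length}(\mathrm{Lie}\,\mathcal T/\mathrm{Lie}\,\mathcal J).$$

For a lattice $L$ let $v(L)$ be the valuation of its determinant with respect to a reference basis over $\bar F$. In $\mathfrak g,\mathfrak g_{der},\mathfrak u_c$ we use the Chevalley basis transported by $t^{-z}$. In $\mathfrak t_\gamma$ and $\mathfrak t_\gamma\cap\mathfrak g_{der}$ we use bases of the cocharacter lattices. The theorem of Chai, Yu and de Shalit [CY] states that $v(\mathrm{Lie}\,\mathcal T)=a(\gamma)/2$.

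The map $\phi=1-\mathrm{Ad}\,\gamma$ has kernel $\mathfrak t_\gamma$, and its determinant on $\mathfrak g/\mathfrak t_\gamma$ has valuation $\Delta(\gamma)$. Let $\Lambda'$ be the projection of $\Lambda_c$ to $\mathfrak t_\gamma\cap\mathfrak g_{der}$ along the image of $\phi$. By (a) we have an exact sequence
$$0\to\mathrm{Lie}\,\mathcal J\to\Lambda\xrightarrow{\phi}\Lambda_{der}\to\Lambda'\to0.$$
Since $v(\Lambda)=v(\Lambda_{der})$, it follows that $v(\mathrm{Lie}\,\mathcal J)=\Delta(\gamma)+v(\Lambda')$.

The differential of $\chi\circ\iota$ at $\gamma$ vanishes on the image of $\phi$. On $\mathfrak u_c$ its determinant is a unit, by 1.4(b). On $\mathfrak t_\gamma\cap\mathfrak g_{der}$ its determinant is the Weyl denominator up to a unit [S1, §8], which has valuation $\Delta(\gamma)/2$. Hence $v(\Lambda')=v(\Lambda_c)-\Delta(\gamma)/2$.

Now $v(\Lambda_c)$ is the sum of the fractional parts of $\beta(z)$, where $\beta$ runs over representatives of the $r$ orbits of $c$ on $R$. The fractional part is constant on each orbit, and the orbits are permuted by $\beta\mapsto-\beta$. It vanishes on exactly $r_\tau$ orbits, by 2.3(a). So $v(\Lambda_c)=(r-r_\tau)/2$. Altogether
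$$\dim Y_P^{reg}=v(\mathrm{Lie}\,\mathcal J)-v(\mathrm{Lie}\,\mathcal T)=d_\gamma .$$
This completes the proof of 2.2(a).

**2.7.** The following is a twisted form of an argument of Spaltenstein, used in the affine case in [KL, §4]. Note that $Y_I$ is closed in $G(F)/I$. We show:

(a) *let $y,y'\in Y_I$. If $y$ lies on an irreducible projective subvariety $Z$ of $Y_I$, then $y'$ lies on one of dimension $\ge\dim Z$.*

Using $T_\gamma(F)$ we may assume that the relative position of $y,y'$ lies in $W_a$. It is then fixed by $\tau$. So it is a product, with lengths adding, of longest elements $w_J$, where each $J$ is a $\tau$-orbit in $S$ with $W_J$ finite [S2, §1]. The intermediate Iwahori subgroups are unique, hence are normalized by $\gamma$, hence give points of $Y_I$. So we may assume that $y,y'$ are in position $w_J$.

The fibres of $Y_I\to Y_{P_J}$ are varieties $\mathcal B_{\bar g}$ as in 1.3. Each point of $Z$ determines a slab. This slab $\Xi$ is constant, since $Z$ is projective and slabs form an affine variety.

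Let $Z'$ be the variety of pairs $(y_1,y_1')\in Z\times Y_I$ in position $w_J$. Locally on $Z$, it is the fibre product over the smooth variety $\Xi$ of $Z$ and of the variety in 1.3(b). Hence a component $Z'_0$ of $Z'$ through $(y,y')$ has dimension $\ge\dim Z$.

If the second projection is generically finite on $Z_0'$, the closure of its image is the required subvariety. Otherwise, for each $(y_1,y_1')\in Z_0'$, the fibre of $Y_I\to Y_{P_J}$ through $y_1'$ meets $Z$ in an infinite set. By 1.3(a) this fibre lies in $Z$. In particular $y'\in Z$. This proves (a).

Let $P$ be very special. The map $Y_I\to Y_P$ is surjective with projective fibres. The inverse image of $Y_P^{reg}$ is the locus where the fibres are finite. So it is open and nonempty, of dimension $d_\gamma$. Taking $y'$ in this set in (a), we get 2.2(b).

## 3. The general case

**3.1.** We now allow any regular semisimple $\gamma$. We write $d_\gamma$ for the number defined in 2.1 for $\gamma$ viewed in the centralizer of $\nu_\gamma$. We write $\mathrm{def}(\gamma)$ for the corresponding integer $r-r_\tau$. The roots outside this centralizer contribute $-\langle2\rho,\bar\nu_\gamma\rangle$ to $\Delta(\gamma)$. Hence

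(a) $d_\gamma=\langle\rho,\bar\nu_\gamma\rangle+(\Delta(\gamma)+\mathrm{def}(\gamma)-a(\gamma))/2$.

For $w\in\tilde W$ let $Y_w(\gamma)=\{g\in G(F)/I;\ g^{-1}\gamma g\in I\dot wI\}$.

An element $x\in\tilde W$ is *straight* if $l(x^n)=nl(x)$ for all $n\ge1$. Define $\nu_x$ by $x^n=t^{n\nu_x}$ for $n$ sufficiently divisible. We say that $w$ is *terminal* if $w=ux$, where for some $K\subset S$ with $W_K$ finite:

- $x$ is straight, has minimal length in $W_Kx$, and satisfies $xKx^{-1}=K$;
- $u\in W_K$ has full support for the automorphism defined by $x$.

**3.2.** Let $K,x$ be as above and let $P=P_K$. Let $M$ be the centralizer of $\nu_x$. Let $V,V^-$ be the intersections with $P$ of the unipotent groups generated by the roots which are positive, resp. negative, on $\nu_x$.

The roots of $\bar P$ are permuted by $x$, so they vanish on $\nu_x$. Hence $P=VP_MV^-$, where $P_M=P\cap M(F)$, and $\bar P=\bar P_M$.

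Since $x$ is straight, the alcoves translated by the powers of $x$ cross each wall at most once. Therefore $\dot x$ normalizes $I\cap M(F)$ and $P_M$. Also the groups $\dot x^iV\dot x^{-i}$ and $V_i^-=\dot x^{-i}V^-\dot x^i$ decrease to $1$ as $i\to\infty$. It follows that
$$P\dot xP=V\cdot P_M\dot x\cdot V^-.$$
We define the reduction of an element of this set to be the image of its middle factor in $\bar P\dot x$. This map is equivariant for $P\times P$. The set $I\dot u\dot xI$ is the inverse image of the Bruhat cell of $u$.

We recall the proof of the following Hodge–Newton decomposition, cf. [KV], [H2].

(a) *Every element of $P\dot xP$ is $P$-conjugate to an element of $P_M\dot x$.*

Let $g=vmv^-$ with $v^-\in V_i^-$. Conjugation by $v^-$ gives $v^-vm$. The set $VP_MV_i^-=P\cap\dot x^{-i}P\dot x^i$ is a group, so $v^-vm\in V\cdot P_M\dot x\cdot V^-_{i+1}$. Passing to the limit, we may assume that $g=vm$. This is conjugate by $v^{-1}$ to $(mvm^{-1})m$. A second passage to the limit gives (a).

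**3.3.** Let $w=ux$ be terminal. We show:

(a) *$Y_w(\gamma)$ is empty unless $\nu_x$ is conjugate to $\nu_\gamma$, and in that case $\dim Y_w(\gamma)\le l(u)+d_\gamma$;*

(b) *if $\nu_x$ is conjugate to $\nu_\gamma$ and $P_M$ is very special in $M$, then $\dim Y_w(\gamma)=l(u)+d_\gamma$ and $T_\gamma(F)$ is transitive on the top components.*

A regular semisimple element of $P_M\dot x$ has Newton cocharacter $\nu_x$. With 3.2(a) this gives the first assertion of (a).

We may now conjugate $\gamma$ so that $\nu_\gamma=\nu_x$. Then $\gamma\in M(F)$. Since $\pi_1(M)$ is torsion free, $x$ is the element $\tau$ of 2.1 for $M$ and $I\cap M(F)$. An element of $G(F)$ which conjugates $\gamma$ into $P_M\dot x$ centralizes $\nu_x$, so it lies in $M(F)$. By 3.2(a) we obtain
$$\{g\in G(F)/P;\ g^{-1}\gamma g\in P\dot xP\}=Y_{P_M},$$
where the right hand side is formed in $M$. Taking $K=\emptyset$ and using 2.2(b), we get $\dim Y_x(\gamma)=d_\gamma$.

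The varieties $Y_x(\gamma)$ and $Y_w(\gamma)$ map to $Y_{P_M}$ with fibres $\mathcal B_{\bar g}$ and $\mathcal Y_u(\bar g)$. So the locus in $Y_{P_M}$ where $e(\bar g)=e$ has dimension $\le d_\gamma-e$. Now (a) follows from 1.2(a). By 1.2(c), the part of $Y_w(\gamma)$ over the non-regular locus has dimension $<l(u)+d_\gamma$.

Let $P_M$ be very special. Let $Y'$ be a component of the fibre over a point of $Y_{P_M}^{reg}$. By 2.2(a) and 1.2(b),(c), the inverse image of $Y^{reg}_{P_M}$ is the union of the $T_\gamma(F)$-translates of $T_\gamma(F)^0Y'$. This last set is irreducible of dimension $d_\gamma+l(u)$. Only finitely many of its translates meet a given Schubert variety (see 2.6). This proves (b).

**3.4.** Consider the split group with the root datum of $G$ over a local field with residue field $\mathbb F_q$, with $q$ large. Let $b$ be an element of its loop group with Newton point $\bar\nu_\gamma$. Let $J_b$ be its twisted centralizer. Let $X_\lambda(b)$ and $X_w(b)$ be the affine Deligne–Lusztig varieties, defined like $X^\lambda_\gamma$ and $Y_w(\gamma)$ with Frobenius-twisted conjugation. We use the following results.

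(a) *$X_\lambda(b)$ is nonempty if and only if $\bar\nu_\gamma\le\lambda$. Its dimension is then $\langle\rho,\lambda-\bar\nu_\gamma\rangle-\mathrm{def}(\gamma)/2$.* See [Ga], [GHKR], [V], [Z].

(b) *Let $w=ux$ be terminal. Then $X_w(b)$ is nonempty if and only if $\nu_x$ is conjugate to $\bar\nu_\gamma$. In that case, taking $b=\dot x$, it has pure dimension $l(u)$, and $J_b$ is transitive on its components with stabilizer $J_b\cap P_K$.* See [H1, §3, §4], [HZZ, §3].

(c) *The number of $J_b$-orbits on the top components of $X_\lambda(b)$ is $m_\lambda(\mu_\gamma)$.* This is the Chen–Zhu conjecture, proved in [ZZ], [N1].

(d) *The stabilizer in $J_b$ of a top component of $X_\lambda(b)$ is a parahoric subgroup of maximal volume.* See [HZZ], [N1].

Take $b=\dot x$. The standard parahoric subgroups of $J_b$ correspond to the $x$-stable standard parahoric subgroups $P'$ of $M$. The index in such a subgroup of the Iwahori subgroup of $J_b$ is a polynomial in $q$, whose degree is the number of positive roots of $\bar P'$. Since $q$ is large, maximal volume implies that $P'$ is very special in the sense of 2.1.

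**3.5.** We recall the Deligne–Lusztig reduction [H1], [H2]. Let $s\in S$.

- If $l(sws)=l(w)$, then $Y_w(\gamma)$ is homeomorphic to $Y_{sws}(\gamma)$.
- If $l(sws)=l(w)-2$, then $Y_w(\gamma)$ is the disjoint union of an $\mathbb A^1$-bundle over $Y_{sws}(\gamma)$ and a $\mathbb G_m$-bundle over $Y_{sw}(\gamma)$.

These statements use only the multiplication rules for Bruhat cells, and the maps are $T_\gamma(F)$-equivariant. The same statements hold for $X_w(b)$ and $J_b$. By a theorem of He and Nie [HN], finitely many such steps lead from any $w$ to terminal elements.

Let $n_0=|R|/2$. The inverse image of $X^\lambda_\gamma$ in $G(F)/I$ is a flag bundle of relative dimension $n_0$. It is the union of the $Y_w(\gamma)$ with $w\in Wt^\lambda W$. Applying the reduction, we get a finite family of terminal elements $w_i=u_ix_i$ and integers $n_i$, depending only on $\lambda$ and the root datum, with the following two properties.

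- The inverse image of $X^\lambda_\gamma$ is partitioned into $T_\gamma(F)$-stable pieces. The $i$-th piece is, up to homeomorphisms, an iterated bundle over $Y_{w_i}(\gamma)$ with irreducible fibres of dimension $n_i$.
- The inverse image of $X_\lambda(b)$ has the same description in terms of the $X_{w_i}(b)$ and $J_b$.

Let $\mathcal I$ be the set of $i$ such that $\nu_{x_i}$ is conjugate to $\nu_\gamma$. By 3.3(a) and 3.4(b), the other indices contribute nothing to either partition. If $\bar\nu_\gamma\not\le\lambda$ then $\mathcal I=\emptyset$ by 3.4(a),(b), and so $X^\lambda_\gamma=\emptyset$.

Assume that $\bar\nu_\gamma\le\lambda$. By 3.4(b), the maximum of $n_i+l(u_i)$ over $\mathcal I$ is $n_0+\dim X_\lambda(b)$. Let $\mathcal I_0$ be the set of indices where it is attained. By 3.4(b),(c) we have $|\mathcal I_0|=m_\lambda(\mu_\gamma)$. By 3.4(d), the hypothesis of 3.3(b) holds for each $i\in\mathcal I_0$.

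So each piece indexed by $\mathcal I_0$ has dimension $n_0+\dim X_\lambda(b)+d_\gamma$ and contributes exactly one $T_\gamma(F)$-orbit of top components. By 3.3(a), all other pieces have smaller dimension. Thus $X^\lambda_\gamma$ is nonempty and 0.4(ii) holds. Finally, by 3.1(a) and 3.4(a),
$$\dim X^\lambda_\gamma=\dim X_\lambda(b)+d_\gamma=\langle\rho,\lambda\rangle+(\Delta(\gamma)-a(\gamma))/2 .$$
Theorem 0.4 is proved.

## References

[Be] R. Bezrukavnikov, *The dimension of the fixed point set on affine flag manifolds*, Math. Res. Lett. 3 (1996).

[BS] B. Bhatt and P. Scholze, *Projectivity of the Witt vector affine Grassmannian*, Invent. Math. 209 (2017).

[Bou] N. Bourbaki, *Groupes et algèbres de Lie*, Ch. IV–VI, Hermann, 1968.

[Bo] A. Bouthier, *Dimension des fibres de Springer affines pour les groupes*, Transform. Groups 20 (2015); correction with J. Chi, ibid. 23 (2018).

[CY] C.-L. Chai and J.-K. Yu, *Congruences of Néron models for tori and the Artin conductor*, with an appendix by E. de Shalit, Ann. of Math. 154 (2001).

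[C1] J. Chi, *Geometry of Kottwitz–Viehmann varieties*, J. Inst. Math. Jussieu 21 (2022).

[C2] J. Chi, *Witt vector affine Springer fibers*, preprint, 2024.

[Ga] Q. Gashi, *On a conjecture of Kottwitz and Rapoport*, Ann. Sci. École Norm. Sup. 43 (2010).

[GHKR] U. Görtz, T. Haines, R. Kottwitz and D. Reuman, *Dimensions of some affine Deligne–Lusztig varieties*, Ann. Sci. École Norm. Sup. 39 (2006).

[H1] X. He, *Geometric and homological properties of affine Deligne–Lusztig varieties*, Ann. of Math. 179 (2014).

[H2] X. He, *On affine Lusztig varieties*, preprint, 2023.

[H3] X. He, *Irreducible components of affine Lusztig varieties*, preprint, 2025.

[HLa] X. He and R. La, *Lusztig varieties for regular elements*, preprint.

[HL] X. He and G. Lusztig, *A generalization of Steinberg's cross-section*, J. Amer. Math. Soc. 25 (2012).

[HN] X. He and S. Nie, *Minimal length elements of extended affine Weyl groups*, Compos. Math. 150 (2014).

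[HNY] X. He, S. Nie and Q. Yu, *Affine Deligne–Lusztig varieties with finite Coxeter parts*, Algebra Number Theory 18 (2024).

[HZZ] X. He, R. Zhou and Y. Zhu, *Stabilizers of irreducible components of affine Deligne–Lusztig varieties*, J. Eur. Math. Soc.

[KL] D. Kazhdan and G. Lusztig, *Fixed point varieties on affine flag manifolds*, Israel J. Math. 62 (1988).

[Ko] R. Kottwitz, *Isocrystals with additional structure II*, Compos. Math. 109 (1997).

[KV] R. Kottwitz and E. Viehmann, *Generalized affine Springer fibres*, J. Inst. Math. Jussieu 11 (2012).

[LLR] Q. Liu, D. Lorenzini and M. Raynaud, *Néron models, Lie algebras, and reduction of curves of genus one*, Invent. Math. 157 (2004).

[L1] G. Lusztig, *On C-small conjugacy classes in a reductive group*, arXiv, 2010.

[L2] G. Lusztig, *From conjugacy classes in the Weyl group to unipotent classes*, arXiv:1003.0412.

[N1] S. Nie, *Irreducible components of affine Deligne–Lusztig varieties*, Camb. J. Math. 10 (2022).

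[N2] S. Nie, *Steinberg's cross-section of Newton strata*, preprint.

[Sp] N. Spaltenstein, *Classes unipotentes et sous-groupes de Borel*, Lecture Notes in Math. 946, Springer, 1982.

[Spr] T. A. Springer, *Regular elements of finite reflection groups*, Invent. Math. 25 (1974).

[S1] R. Steinberg, *Regular elements of semisimple algebraic groups*, Publ. Math. IHÉS 25 (1965).

[S2] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. Amer. Math. Soc. 80 (1968).

[V] E. Viehmann, *The dimension of some affine Deligne–Lusztig varieties*, Ann. Sci. École Norm. Sup. 39 (2006).

[ZZ] R. Zhou and Y. Zhu, *Twisted orbital integrals and irreducible components of affine Deligne–Lusztig varieties*, Camb. J. Math. 8 (2020).

[Z] X. Zhu, *Affine Grassmannians and the geometric Satake in mixed characteristic*, Ann. of Math. 185 (2017).
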